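\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\GC}{G_{\C}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Transparent connections over Anosov manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
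Let $M$ be a closed manifold with Anosov geodesic flow. For every compact connected
structure group we determine the connections whose holonomy is trivial along all closed
geodesics. In dimension at least three there is only the trivial one. On an orientable
surface they all arise from the trivial connection by finitely many B\"acklund
transformations, and they are classified by holomorphic bundles on $M\times M$
trivialised away from the diagonal.
\end{abstract}

\maketitle

\section{Introduction}

Consider a closed connected Riemannian manifold $(M,g)$, a compact connected Lie group $G$
and a connection $A$ on a principal $G$-bundle $P\to M$. One calls $A$ {\it transparent}
when its holonomy around each closed geodesic is trivial. Such connections measure the
failure of uniqueness, at the trivial connection, in the problem of recovering a connection
from its holonomy along closed geodesics. Through the trace formula, this problem is tied
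to the spectrum of the connection Laplacian \cite{CL1}.

It is useful to allow also a Higgs field, that is, a section $\Phi$ of $\ad P$. In a local
trivialisation of $P$, the {\it pair} $(A,\Phi)$ is the $\g$-valued function
$\A(x,v)=A_x(v)+\Phi(x)$ on the unit sphere bundle $\pi:SM\to M$. Let $\phi_t$ be the
geodesic flow and $X$ its generator. The equation $\dot C=-\A(\phi_t(x,v))C$ lifts $\phi_t$
to $\pi^*P$, and the pair is transparent if this lift has trivial return map over every
closed orbit.

\begin{Definition}
A {\it framing} of a pair is a smooth section $u$ of $\pi^*P$ with $X(u)+\A u=0$. A pair
that has a framing is {\it cohomologically trivial}.
\end{Definition}

We call $M$ {\it Anosov} if $\phi_t$ is an Anosov flow, as happens in negative curvature.
Transparency and cohomological triviality are then equivalent.

Paternain began the study of transparent connections on negatively curved surfaces in
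\cite{P1}. In \cite{P2} he proved that, on such a surface, B\"acklund transformations
generate all transparent $SU(2)$-connections, and he raised the cases of $U(n)$, of other
groups and of non-trivial bundles. He treated $SO(3)$-pairs in \cite{P3}; see also the
survey \cite{P4}. These results rest on the fact that a framing has a finite Fourier series
in the velocity. That fact is known in negative curvature in all dimensions
\cite{P1,GPSU,PS1}. On Anosov surfaces the corresponding statement for the transport
equation is known for the trivial connection \cite{PSU,Gu}, and the general case is listed
as an open question in \cite{GPSU}. In dimension at least three, non-trivial transparent
connections have been excluded under extra hypotheses: for sums of line bundles \cite{CL1},
and in negative curvature when there are no twisted conformal Killing tensors \cite{GPSU}
or when the rank is small compared with the dimension \cite{CL2}.

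Here we treat every $G$, every $P$ and every Anosov metric. The main result is Theorem
\ref{thm:main}: {\it if $\dim M\geq 3$, every transparent pair is trivial, and if $M$ is an
orientable surface, every transparent connection is obtained from the trivial one by
finitely many B\"acklund transformations.} On surfaces we prove two further results.
Framed pairs correspond to holomorphic $\GC$-bundles on $M\times M$ trivialised off the
diagonal (Theorem \ref{thm:corr}), so their classification depends only on the conformal
class of $g$. Moreover, two arbitrary unitary pairs have the same holonomy traces exactly
when B\"acklund transformations lead from one to the other (Theorem \ref{thm:wilson}).

The result in higher dimensions comes from a Chern--Simons identity, which evaluates the
curvature term in the Pestov identity with a connection \cite{GPSU}. On surfaces the key
point is that the transport twistor space of Bohr and Paternain \cite{BP} is strongly
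pseudoconvex when $g$ is Anosov. This answers a question of Bohr, Lefeuvre and Paternain
\cite{BLP}, and it yields the finiteness of the Fourier series for all connections and
Higgs fields, unitary or not (Theorem \ref{thm:finite}).

Several ideas are borrowed. The duality between finite degree and fibrewise holomorphic
distributions comes from \cite{PSU,Gu}. The model for the pseudoconvexity is the quotient
of the bidisc by a Fuchsian group \cite{DO}. Loop group factorisation was applied to
transport equations in \cite{PS2}. Our transformations extend those of \cite{P2} in the way
that the flag transformations of \cite{BR} extend Uhlenbeck's unitons \cite{U}. The scheme
for lowering the degree follows \cite{U,P2}, and passing between connections through an
intermediate Higgs field appears for $SO(3)$ in \cite{P3}.

\section{Preliminary results}\label{sec:prelim}

Fix an embedding $G\subset U(n)$, let $\GC\subset GL(n,\C)$ be the complexification, and
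put $\langle a,b\rangle=\tr(ab^*)$. We compute in local trivialisations of $P$. A change of
trivialisation $k$ replaces $u$ by $ku$ and $\A$ by
\[k\cdot\A:=-X(k)k^{-1}+k\A k^{-1}.\]
We use the same notation when $k$ depends on $v$. A pair is {\it trivial} if it is
isomorphic to the product connection with $\Phi=0$. Let $\alpha$ be the contact form of
$SM$, let $d\mu$ be the Liouville measure, and set $(\sigma u)(x,v)=u(x,-v)$.

We use the Liv\v sic theorem in the following form.

\begin{Theorem}[{\cite[Theorem 1.3]{CL1}}]\label{thm:livsic}
Let $M$ be Anosov. Suppose that unitary connections on two Hermitian bundles over $SM$ have
holonomies with equal traces along each primitive closed orbit. Then there is a smooth
unitary isomorphism between the bundles which intertwines parallel transport along the flow.
\end{Theorem}

\begin{Lemma}\label{lem:framing}
On an Anosov manifold a transparent pair has a framing $u$, unique up to right
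multiplication by an element of $G$. Moreover, $\Phi=0$ if and only if $\sigma u=uq$ for
some $q\in G$, and then $q^2=\Id$.
\end{Lemma}

\begin{proof}
Apply Theorem \ref{thm:livsic} to the product connection and to $\pi^*A+\Phi\alpha$ on
$\pi^*(P\times_G\C^n)$. This gives an invariant unitary frame $u$. The flow has a dense
orbit. After multiplication by a constant, $u$ lies in $\pi^*P$ at one point of that orbit,
and hence everywhere. Two framings differ by a first integral, which is constant.
Finally $\sigma X=-X\sigma$, so $\sigma u$ is a framing of $(A,-\Phi)$. Since
$\A=-X(u)u^{-1}$, the last assertion follows.
\end{proof}

Suppose now that $M$ is an oriented surface with Gaussian curvature $K$ and canonical
bundle $K_M$. With $V$ the vertical vector field we have
\[[V,X]=H,\qquad [V,H]=-X,\qquad [X,H]=KV.\]
For a vector bundle $E\to M$, let $\Omega_k(E)$ consist of the smooth sections of $\pi^*E$
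with $Vu=iku$. We omit $E$ for scalar functions. Every section is a sum of {\it modes}
$u_k\in\Omega_k(E)$, and it has {\it finite degree} if only finitely many are non-zero.
Pairs are locally the $\g$-valued functions with modes in $\{-1,0,1\}$.

The operators $\eta_\pm=(X\mp iH)/2$ of \cite{GK} map $\Omega_k$ to $\Omega_{k\pm1}$, and
\begin{equation}\label{eq:comm}
\eta_-\eta_+=\eta_+\eta_-+\tfrac k2K\quad\text{on }\Omega_k.
\end{equation}
If $g=e^{2\lambda}|dz|^2$ and $\theta$ is the angle in the fibre, then
\begin{equation}\label{eq:eta}
\eta_-=e^{-\lambda-i\theta}(\partial_{\bar z}-i\lambda_{\bar z}\partial_\theta),\qquad
\eta_+=e^{-\lambda+i\theta}(\partial_{z}+i\lambda_{z}\partial_\theta).
\end{equation}
For a connection $A=A_{-1}+A_1$ on $E$ put $\mu_\pm=\eta_\pm+A_{\pm1}$. Elements of
$\Omega_k(E)$ are sections of $E\otimes K_M^k$, and $\mu_-$ is the operator $\db_A$ of this
bundle. In particular, in genus at least two, $\eta_-:\Omega_k\to\Omega_{k-1}$ is onto for
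$k\geq2$, and for $k=1$ its range consists of the functions of mean zero.

Anosov manifolds have no conjugate points. An oriented Anosov surface has genus at least
two, and its unstable and stable bundles give continuous functions $r_+>r_-$ on $SM$,
differentiable along the flow, with
\begin{equation}\label{eq:ric}
Xr_\pm+r_\pm^2+K=0.
\end{equation}
See \cite{E,K} for these facts.

\section{Rigidity in dimension at least three}

Let $\dim M=m+1$ and let $\cN\to SM$ have fibre $v^\perp$ at $(x,v)$. For a section $e$ of
$\cN$, write $e^V$ and $e^H$ for its vertical and horizontal lifts, $\dot e$ for its
covariant derivative along the flow, and $Re=R(e,v)v$. The standard structure equations are
\begin{equation}\label{eq:struct}
[X,e^V]=\dot e^V-e^H,\qquad [X,e^H]=\dot e^H+(Re)^V .
\end{equation}
If $e_1,\dots,e_m$ is an orthonormal frame of $\cN$ and $\alpha,\nu_j,\theta_j$ is the
coframe dual to $X,e_j^V,e_j^H$, then $d\alpha=\sum\nu_j\wedge\theta_j$. We orient $SM$ by
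$\alpha\wedge(d\alpha)^m=m!\,d\mu$. For a section $f$ of $\mathrm{Hom}(\cN,\g)$ put
\[I(f)=\int_{SM}\bigl(|\dot f|^2-\langle f\circ R,f\rangle\bigr)\,d\mu .\]

\begin{Lemma}\label{lem:cs}
Let $m\geq2$, let $u$ be a framing of $(A,\Phi)$ and set $f(e)=u^{-1}e^V(u)$. Then
\[I(f)+m\int_{SM}|\Phi|^2\,d\mu=0.\]
\end{Lemma}

\begin{proof}
Following \cite{P2}, consider the globally defined $\g$-valued $1$-form
\[B=u^{-1}du+u^{-1}(\pi^*A+\Phi\alpha)u.\]
It satisfies $B(X)=0$ and $B(e^V)=f(e)$. Its curvature is
\begin{equation}\label{eq:F}
F=dB+B\wedge B=u^{-1}(\beta+\Phi\,d\alpha)u,\qquad
\beta=\pi^*F_A+\pi^*(d_A\Phi)\wedge\alpha .
\end{equation}
The form $\beta$ involves none of the $\nu_j$, and $\iota_Xd\alpha=0$. Hence $F(X,e^V)=0$.
By \eqref{eq:struct} this means $B(e^H)=-\dot f(e)$, and therefore
\begin{equation}\label{eq:jacobi}
F(X,e^H)=-\ddot f(e)-f(Re).
\end{equation}

The Chern--Simons form $\tau=\tr(B\wedge F-\frac13B\wedge B\wedge B)$ satisfies
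$d\tau=\tr(F\wedge F)$. As $m\geq2$, we may apply Stokes' theorem to
$\tau\wedge\alpha\wedge(d\alpha)^{m-2}$, which gives
\begin{equation}\label{eq:stokes}
\int_{SM}\tau\wedge(d\alpha)^{m-1}
=\int_{SM}\tr(F\wedge F)\wedge\alpha\wedge(d\alpha)^{m-2}.
\end{equation}
Insert \eqref{eq:F} on the right. A term containing $\beta$ involves at most $m-1$ of the
$\nu_j$, so it vanishes. The right side is thus
$\int\tr(\Phi^2)\,\alpha\wedge(d\alpha)^m=-m!\int|\Phi|^2d\mu$.

The left side is $(m-1)!\int\sum_j\tau(X,e_j^V,e_j^H)\,d\mu$. Since $B(X)=0$ and
$F(X,e_j^V)=0$,
\[\tau(X,e_j^V,e_j^H)=-\tr\bigl(f(e_j)F(X,e_j^H)\bigr)=\langle F(X,e_j^H),f(e_j)\rangle .\]
By \eqref{eq:jacobi} and an integration by parts, the left side of \eqref{eq:stokes} equals
$(m-1)!\,I(f)$.
\end{proof}

\begin{Theorem}\label{thm:high}
On a closed connected manifold of dimension at least three without conjugate points, every
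cohomologically trivial pair is trivial.
\end{Theorem}

\begin{proof}
The quadratic form $I$ is non-negative. Indeed, for any section $f$, the index form of
$t\mapsto\sin(\pi t/T)f(\phi_t(x,v))$ on $[0,T]$ is non-negative because there are no
conjugate points. Integration over $SM$ gives
$\frac T2I(f)+\frac{\pi^2}{2T}\|f\|^2\geq0$, and we let $T\to\infty$.

For the section $f$ of Lemma \ref{lem:cs} we deduce that $\Phi=0$ and $I(f)=0$. So $f$
minimises $I$, whence $\ddot f+f\circ R=0$. By \eqref{eq:F} and \eqref{eq:jacobi},
$F_A(v,e)=0$ whenever $e\perp v$, and $A$ is flat. Each non-trivial conjugacy class of
$\pi_1(M)$ contains a closed geodesic, so the holonomy representation of $A$ is trivial.
\end{proof}

\begin{Remark}
Under these hypotheses transparency alone would not suffice. If $\Sigma$ is an oriented
hyperbolic surface, the pull-back of its Levi-Civita connection to $\Sigma\times S^1$ is
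transparent and is not flat.
\end{Remark}

\section{Finite degree on Anosov surfaces}

From here on, except in part (1) of Theorem \ref{thm:main}, $M$ is an oriented Anosov
surface.

We recall the twistor space of \cite{BP,BLP}, without its boundary. Let $Z\subset TM$ be
the open unit disc bundle, with zero section $M$. Identify $Z\setminus M$ with
$SM\times(0,\infty)$ by $(x,v,y)\mapsto(x,e^{-y}v)$. The complex vector fields
\[\bar L_1=\partial_y-iV,\qquad
\bar L_2=e^y\eta_-+e^{-y}\eta_+=\cosh y\,X+i\sinh y\,H\]
commute. In the coordinates $z$ and $\omega=e^{-y+i\theta}$, formula \eqref{eq:eta} gives
\[\bar L_1=-2\bar\omega\partial_{\bar\omega},\qquad
\omega\bar L_2=e^{-\lambda}\bigl(\partial_{\bar z}+\omega^2\partial_z
+i(\omega^2\lambda_z-\lambda_{\bar z})\partial_\theta\bigr).\]
So $\partial_{\bar\omega}$ and $\omega\bar L_2$ are smooth across $M$ and span the
$(0,1)$-vectors of a complex structure on $Z$. The zero section and the fibres are complex
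curves, and $M\cdot M=\chi(M)<0$.

Call a function defined for small $y>0$ {\it regular} if it extends smoothly to $y=0$. The
$(1,0)$-fields $e_1=yL_1$, $e_2=L_2$ and their conjugates preserve regular functions. We
have $[e_1,e_2]=0$ and
\begin{equation}\label{eq:brackets}
\begin{aligned}
{[e_1,\bar e_1]}&=\bar e_1-e_1,\\
[e_1,\bar e_2]&=y(\tanh y+\coth y)\,\bar e_2+y(\tanh y-\coth y)\,e_2,\\
[e_2,\bar e_2]&=y^{-1}\sinh y\cosh y\,K\,(e_1-\bar e_1).
\end{aligned}
\end{equation}
All coefficients here are regular.

\begin{Lemma}\label{lem:levi}
There is a real function $h\in C^\infty(SM)$ such that, for $\psi=h-\log y$, the matrix
$\partial\db\psi(e_j,\bar e_k)$ is regular and is positive definite at $y=0$.
\end{Lemma}

\begin{proof}
We have $\partial\db\psi(e_j,\bar e_k)=e_j\bar e_k\psi-[e_j,\bar e_k]^{0,1}\psi$. The
functions $\bar e_1\psi=-1-iyVh$ and $\bar e_2\psi=\cosh y\,Xh+i\sinh y\,Hh$ are regular.
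By \eqref{eq:brackets} the matrix is regular, and at $y=0$ it equals
\[\begin{pmatrix}1&-Xh\\-Xh&X^2h-K\end{pmatrix}.\]
So we need $X^2h-(Xh)^2-K>0$. For $h_0=\frac12\log(r_+-r_-)$, equation \eqref{eq:ric} gives
$Xh_0=-\frac12(r_++r_-)$ and
\[X^2h_0-(Xh_0)^2-K=\tfrac14(r_+-r_-)^2>0.\]
The functions $h_0$, $Xh_0$ and $X^2h_0$ are continuous. Hence the inequality persists for
$\int\rho(t)\,h_0\circ\phi_t\,dt$ if $\rho$ is a sufficiently narrow mollifier. Fix $\rho$
and replace $h_0$ in this integral by a uniformly close smooth function. Derivatives along
$X$ fall on $\rho$, so the inequality still holds.
\end{proof}

\begin{Theorem}\label{thm:convex}
The complex surface $Z$ is strongly pseudoconvex, hence holomorphically convex. Its only
irreducible compact curve is $M$, and global holomorphic functions give local coordinates
at each point of $Z\setminus M$.
\end{Theorem}

\begin{proof}
By Lemma \ref{lem:levi}, $Z$ has an exhaustion function which is strictly plurisubharmonic
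outside a compact set. By Grauert's theorem \cite{G1,G2}, $Z$ is then holomorphically
convex, and there is a proper holomorphic map onto a Stein space which contracts the compact
curves and is biholomorphic elsewhere.

Suppose that $C\neq M$ is an irreducible compact curve. It is homologous to $kM$ for some
integer $k$. It meets some fibre without being contained in it, so $k>0$. Then
$C\cdot M=k\chi(M)<0$, which is impossible for distinct irreducible curves.
\end{proof}

Let $\Lambda=\cO(-M)$. Away from $M$ this line bundle is trivialised by the section $1$.

\begin{Lemma}\label{lem:positive}
There is a smooth Hermitian metric on $\Lambda$ whose curvature form $\Theta$ is a complete
K\"ahler form on $Z$, and such that $|1|^2=e^{-C\psi}$ for small $y$, with $C\geq1$.
\end{Lemma}

\begin{proof}
Since $\deg\Lambda|_M>0$, there is a metric with $|1|=1$ outside a compact set whose
curvature $\Theta_0$ is positive on vectors tangent to $M$. Let $\psi_1$ have compact
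support and agree near $M$ with the squared norm of the canonical section of $\cO(M)$.
Along $M$ the form $i\partial\db\psi_1$ is semipositive with kernel $TM$. So for large
$C_1$ the form $\Theta_1=\Theta_0+C_1i\partial\db\psi_1$ is positive on a neighbourhood $U$
of $M$.

Take a large number $c$ and a smooth convex function $\rho$ which vanishes on
$(-\infty,c]$, has $\rho'>0$ on $(c,\infty)$ and has $\rho'=1$ near infinity. Then
$\psi_3=\rho(\psi)$, extended by zero, is plurisubharmonic on $Z$. It is strictly so off
the compact set $Z_0=\{\psi_3=0\}$.

By Theorem \ref{thm:convex} there are finitely many holomorphic functions $f_j$ such that
$\sum|f_j|^2$ is strictly plurisubharmonic on $Z_0\setminus U$. Let $\psi_2$ have compact
support and equal this sum near $Z_0$. For large $C_2$ the compactly supported form
$\Theta_2=\Theta_1+C_2i\partial\db\psi_2$ is positive near $Z_0$. For large $C$ the form
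$\Theta=\Theta_2+Ci\partial\db\psi_3$ is then positive everywhere. It is the curvature of
the original metric multiplied by a constant times $e^{-C_1\psi_1-C_2\psi_2-C\psi_3}$.

For small $y$ we have $\Theta=Ci\partial\db\psi$. By Lemma \ref{lem:levi} this metric is
uniformly equivalent to the one making $e_1,e_2$ orthonormal. Thus $\log y$ has bounded
gradient there, and $\Theta$ is complete.
\end{proof}

Now let $E\to M$ be a complex vector bundle with an arbitrary connection $A$ and an
arbitrary endomorphism $\Phi$. Put $D=X+A+\Phi=\mu_-+\Phi+\mu_+$, and fix an auxiliary
Hermitian metric on $E$.

\begin{Lemma}\label{lem:solve}
There is $m_0$ such that for all $m\geq m_0$ and $\varphi\in\Omega_m(E)$ the equation
$Dw=\varphi$ has a distributional solution of the form $w=\sum_{k>m}w_k$.
\end{Lemma}

\begin{proof}
Let $\cE$ be the pull-back of $E$ to $Z$. Define $\db$ on $\cE$ by letting $\bar L_1$ act
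as the fibre derivative and $\bar L_2$ as
\[D_y=e^y\mu_-+\Phi+e^{-y}\mu_+ .\]
These operators commute and $\omega D_y$ is smooth across $M$, so $\cE$ is a holomorphic
bundle. In a unitary frame of $E$, the Chern connection form of $\cE$ takes regular values
on $e_j$ and $\bar e_j$. By Lemma \ref{lem:levi} and \eqref{eq:brackets}, the Levi-Civita
connection of $\Theta$ also has regular coefficients in the frame $e_j,\bar e_j$. Using
\eqref{eq:brackets} again, the curvatures of $\cE$ and of $K_Z$ are bounded with respect to
$\Theta$. Hence there is $m_0\geq2$ such that, for $m\geq m_0$, the curvature of
$\cE\otimes K_Z^{-1}\otimes\Lambda^{m+1}$ is at least $\Theta\otimes\Id$ in the sense of
Nakano.

On a complete K\"ahler surface this curvature bound implies that each $\db$-closed $L^2$
form of type $(2,1)$ is $\db$ of an $L^2$ form \cite[Theorem VIII.6.1]{D}. Equivalently,
each $\db$-closed $L^2$ form of type $(0,1)$ with values in $\cE\otimes\Lambda^{m+1}$ is
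$\db$ of an $L^2$ section.

Define an $\cE$-valued $(0,1)$-form by $\beta(\bar L_1)=0$ and
$\beta(\bar L_2)=e^{-my}\varphi$. It is closed because $\bar L_1(e^{-my}\varphi)=0$. Near
$M$, the value $\beta(\omega\bar L_2)$ is $\omega^{m+1}$ times a smooth function of $z$. A
local holomorphic defining function of $M$ is holomorphic on the fibres, so it is $\omega$
times a smooth nowhere zero function. Thus $\beta$ is a smooth form with values in
$\cE\otimes\Lambda^{m+1}$. For small $y$ the volume form is comparable to
$y^{-3}dy\,d\mu$, so the $L^2$ norm there has weight $y^pdy\,d\mu$ with
$p=C(m+1)-3\geq0$. In particular $\beta\in L^2$.

Let $W$ be an $L^2$ solution of $\db W=\beta$. It is smooth by ellipticity. As a section of
$\cE$ it is holomorphic on the fibres and vanishes to order $m+1$ on $M$. Therefore
$W=\sum_{k>m}e^{-ky}w_k$ with $w_k\in\Omega_k(E)$, and
\[\sum_k\|w_k\|^2\int_0^1e^{-2ky}y^p\,dy<\infty .\]
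So $\|w_k\|$ grows at most polynomially and $w=\sum w_k$ is a distribution. Comparing modes
in $D_yW=e^{-my}\varphi$ gives $Dw=\varphi$.
\end{proof}

\begin{Theorem}\label{thm:finite}
Let $A$ and $\Phi$ be any connection and endomorphism of a complex vector bundle over an
oriented Anosov surface. If $u$ is smooth and $(X+A+\Phi)u$ has finite degree, then $u$ has
finite degree.
\end{Theorem}

\begin{proof}
Let $D'$ be the operator on $\pi^*E^*$ defined by $X(w,u)=(D'w,u)+(w,Du)$, where
$(\cdot,\cdot)$ is the bilinear pairing. It has the same form as $D$. For large $m$ and any
$\varphi\in\Omega_m(E^*)$, solve $D'w=\varphi$ by Lemma \ref{lem:solve}. If $m$ is also at
least the degree of $Du$, then
\[\int_{SM}(\varphi,u_{-m})\,d\mu=\int_{SM}(D'w,u)\,d\mu=-\int_{SM}(w,Du)\,d\mu=0 .\]
Hence $u_{-m}=0$ for large $m$. The same argument on the conjugate bundle disposes of the
positive modes.
\end{proof}

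\section{A general correspondence}\label{sec:corr}

From now on $\omega=e^{i\theta}$, and we also treat $\omega$ as a formal variable. We need
two standard decompositions of an element $h\in\GC(\C((\omega)))$; see
\cite[Chapter 8]{PrS}.
\begin{itemize}
\item[(I)] One has $h=u^{-1}b$, where $u:S^1\to G$ is a Laurent polynomial and
$b\in\GC(\C[[\omega]])$. The factors are unique up to $(u,b)\mapsto(ku,kb)$ with $k\in G$.
\item[(C)] One has $h=b\,\nu(\omega)^{-1}c$ with $b,c\in\GC(\C[[\omega]])$ and a
cocharacter $\nu:\C^*\to\GC$. We call $\nu$ the {\it type} of $h$. It is unique up to
conjugacy, and it lies in the coroot lattice exactly when the loop $u$ in (I) is
null-homotopic.
\end{itemize}

Let $\cS$ be the sheaf on $M$ of formal series $\sum_{k\geq k_0}w_k$ with $w_k$ a smooth
function of mode $k$, and let $\cS_+$ consist of those with $k_0=0$. Then $X$ is a
derivation of $\cS$. Let $\cK$ and $\cR$ be its kernels in $\cS$ and $\cS_+$.

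\begin{Lemma}\label{lem:local}
For any pair, $X(b)+\A b=0$ has a solution $b\in\GC(\cS_+)$ near each point of $M$.
\end{Lemma}

\begin{proof}
On a small disc choose a $\GC$-valued function $b_0$ with $\mu_-b_0=0$. Then
$b_0^{-1}\cdot\A$ has no negative modes. Suppose that $\A'$ has only modes $\geq k\geq0$.
Solve $\eta_-Y_{k+1}=-\A'_k$ on the same disc, with $Y_{k+1}$ of mode $k+1$ and with values
in $\g_\C$. Then $\exp(-Y_{k+1})\cdot\A'$ has only modes $\geq k+1$. The product
$b=b_0\exp(Y_1)\exp(Y_2)\cdots$ converges formally and $b^{-1}\cdot\A=0$.
\end{proof}

Let $\Delta$ be the diagonal of the complex surface $M\times M$. Write $\cO$ for the
structure sheaf of $M\times M$, write $\hat\cO$ for its formal completion along
$\Delta\cong M$, and append $(*\Delta)$ to allow poles on $\Delta$. Over a coordinate disc
$U$ we have $\hat\cO(U)=\cO_M(U)[[z-z']]$. We denote the exchange of the two factors by
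$\sigma$ as well.

\begin{Lemma}\label{lem:diag}
There is an isomorphism of sheaves of $\C$-algebras $\hat\cO(*\Delta)\to\cK$ which maps
$\hat\cO$ onto $\cR$, commutes with $\sigma$, and turns restriction to $\Delta$ into taking
the mode zero.
\end{Lemma}

\begin{proof}
Cover $M$ by coordinate discs $(U_a,z_a)$ with $z_a=\varphi_{ab}(z_b)$. We construct
$\zeta^a=z_a+\zeta^a_1+\zeta^a_2+\cdots\in\cR(U_a)$ such that $\zeta_1^a$ has no zeros and
\begin{equation}\label{eq:glue}
\zeta^a=\varphi_{ab}(\zeta^b).
\end{equation}
Here the right side is expanded in a Taylor series about $z_b$.

By Gauss--Bonnet there is $c>0$ such that $1+c^2K/4$ has mean zero. Choose
$\beta\in\Omega_1$ with $\eta_-\beta=-1-c^2K/4$, and put
\[\zeta^a_1=c\,\eta_+z_a,\qquad
\zeta^a_2=\tfrac12c^2\eta_+^2z_a+\beta\,\eta_+z_a .\]
By \eqref{eq:comm}, $\eta_-\zeta_1^a=0$ and
$\eta_-\zeta_2^a=(c^2K/4+\eta_-\beta)\eta_+z_a=-\eta_+z_a$. The chain rule gives
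\eqref{eq:glue} in the modes $\leq2$.

Let $k\geq3$ and suppose that the modes below $k$ have been found. Solve
$\eta_-\zeta_k^a=-\eta_+\zeta^a_{k-2}$ on each $U_a$, and let $\delta_{ab}$ be the mode $k$
of $\zeta^a-\varphi_{ab}(\zeta^b)$. Since $X\varphi(\zeta)=\varphi'(\zeta)X\zeta$, we have
$\eta_-\delta_{ab}=0$. So the sections $\delta_{ab}\,\partial/\partial z_a$ form a
holomorphic \v Cech cocycle with values in $K_M^{k-1}$. As $H^1(M,K_M^{k-1})=0$, we can add
holomorphic terms to the $\zeta^a_k$ so that \eqref{eq:glue} holds in mode $k$. This
completes the construction.

By \eqref{eq:glue}, the substitution $F(z,z')\mapsto F(\zeta,\sigma\zeta)$ is independent
of the chart. It commutes with $\sigma$, and it sends $f(z)(z-z')^k$ to an element of $\cK$
with lowest term $f(z)(2\zeta_1)^k$. The lowest term of any element of $\cK$ is killed by
$\eta_-$, so it has this form for a unique holomorphic $f$. Successive approximation shows
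that the substitution is bijective.
\end{proof}

\begin{Definition}
A {\it $\GC$-divisor on the diagonal} is a global section of the quotient sheaf
$\GC(\cO(*\Delta))/\GC(\cO)$ on $M\times M$.
\end{Definition}

If $h_a$ are local representatives of a divisor, the $h_a^{-1}h_b$ are transition
functions. So a divisor amounts to a holomorphic $\GC$-bundle with a trivialisation off
$\Delta$ which is meromorphic along $\Delta$. The group $G$ acts on divisors by left
multiplication.

\begin{Lemma}\label{lem:formal}
Replacing $\cO$ by $\hat\cO$ does not change the set of divisors.
\end{Lemma}

\begin{proof}
We compare the stalks of the two quotient sheaves at a point of $\Delta$. The natural map
is injective, since a pole can be read off the formal expansion. Let
$\hat h\in\GC(\hat\cO(*\Delta))$. Truncation at a high power of $z-z'$ gives
$h_1\in GL(n,\cO(*\Delta))$ with $h_1^{-1}\hat h=\Id+O(z-z')$. Being reductive, $\GC$ is
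the stabiliser of a vector $v_0$ in a rational representation of $GL(n,\C)$. Now
$h_1^{-1}v_0=h_1^{-1}\hat hv_0=v_0+O(z-z')$ is a holomorphic map into the orbit of $v_0$.
Locally it therefore equals $kv_0$ with $k\in GL(n,\cO)$. Then $h_1k$ takes values in $\GC$
and represents the class of $\hat h$.
\end{proof}

\begin{Theorem}\label{thm:corr}
There is a $G$-equivariant bijection between isomorphism classes of framed pairs
$(P,A,\Phi,u)$ and $\GC$-divisors on the diagonal of $M\times M$. The holomorphic bundle of
the divisor restricts on $\Delta$ to $(P_\C,\db_A)$. The Higgs field vanishes if and only
if there is $q\in G$ such that, for each local representative $h$, the function
$h^{-1}q\,\sigma(h)$ is holomorphic and equals $\Id$ on $\Delta$.
\end{Theorem}

\begin{proof}
By Lemmas \ref{lem:diag} and \ref{lem:formal}, divisors are global sections of
$\GC(\cK)/\GC(\cR)$. A framing $u$ has finite degree by Theorem \ref{thm:finite}. With $b$
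as in Lemma \ref{lem:local}, we get $h=u^{-1}b\in\GC(\cK)$. Another choice of $b$
multiplies $h$ on the right by an element of $\GC(\cR)$, so we obtain a divisor.

Conversely, let $h\in\GC(\cK(U))$ represent a divisor on a small disc. Factor $h=u^{-1}b$
at each point by (I), with $u=\Id$ at $\omega=1$. We check that $u$ is smooth. Put
$\cH=\C[[\omega]]^n$ and $W=h\cH=u^{-1}\cH$, and choose $N$ with
$\omega^N\cH\subset W\subset\omega^{-N}\cH$ on $U$. Identify
$\omega^{-N}\cH/\omega^{N+1}\cH$ with a space of Laurent polynomials, with the $L^2$ inner
product. If $\Pi$ is the projection onto $\cH$ that discards negative powers, then
$h\Pi h^{-1}$ induces a smooth family of projections on this finite-dimensional space. So
$W$, and likewise $\omega W$, defines a smooth subbundle. The orthogonal complement of the
second in the first is $u^{-1}\C^n$, and $u^{-1}$ is the inverse of evaluation at
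$\omega=1$ on this complement. Thus $u$ is smooth and $b=uh\in\GC(\cS_+)$.

Since $X(h)=0$, we have $\A:=-X(u)u^{-1}=-X(b)b^{-1}$. The second expression has only modes
$\geq-1$, and the first is $\g$-valued. So the modes of $\A$ lie in $\{-1,0,1\}$ and $\A$
is a pair. By the uniqueness in (I), the functions $u$ on overlapping discs differ on the
left by smooth $G$-valued functions of $x$. These define $P$, and the local framed pairs
glue. The same uniqueness shows that the two constructions are mutually inverse. The modes
$b_0$ are local holomorphic sections of $(P_\C,\db_A)$, which identifies the restriction to
$\Delta$.

If $\sigma u=uq$, then $h^{-1}q\,\sigma(h)=b^{-1}\sigma(b)$ lies in $\GC(\cR)$ and has mode
zero $\Id$. Conversely, suppose that $c=h^{-1}q\,\sigma(h)$ has these properties. Then (I)
gives $(\sigma u)q^{-1}=ku$ and $\sigma b=kbc$ for some $k:U\to G$. The mode zero of the
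second equation shows that $k=\Id$. Now apply Lemma \ref{lem:framing}.
\end{proof}

\begin{Remark}
By Lemma \ref{lem:framing}, gauge classes of transparent pairs correspond to $G$-orbits of
divisors. Both this set and the subset corresponding to connections involve only the
Riemann surface $M$. The bijection itself depends on $g$ and on the choices made in Lemma
\ref{lem:diag}.
\end{Remark}

\section{The B\"acklund transformation}\label{sec:back}

Let $(A,\Phi)$ be a pair on $P$, and let $\xi$ be a smooth section of $\ad P$ with
$e^{2\pi\xi}=\Id$. The solutions of this equation in $\g$ form a discrete union of adjoint
orbits, so $\xi$ is constant in suitable local trivialisations. In such a trivialisation
put $a=e^{\theta\xi}$. If we change the trivialisation by $k$ and the angle by
$\vartheta(x)$, the new function $a'$ satisfies $a'ka^{-1}=ke^{\vartheta\xi}$, which
depends only on $x$. These are the transition functions of a bundle $P^\xi\to M$. The
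functions $a$ define an isomorphism $a:\pi^*P\to\pi^*P^\xi$ with $a^{-1}V(a)=\xi$.

Let $\g_j\subset\ad P\otimes\C$ be the eigenbundle on which $\ad\xi=ij$.

\begin{Theorem}\label{thm:back}
The function $a\cdot\A=-X(a)a^{-1}+a\A a^{-1}$ is a pair on $P^\xi$ if and only if
\begin{equation}\label{eq:back}
\db_A\xi\ \text{ takes values in }\ \g_1\oplus\g_2,\qquad
\Phi\in\g_{-1}\oplus\g_0\oplus\g_1 .
\end{equation}
In that case the two pairs have conjugate holonomies along each closed geodesic, and a
framing $u$ of the first gives a framing $au$ of the second.
\end{Theorem}

\begin{proof}
With $\xi$ constant, $X(a)a^{-1}=X(\theta)\xi$ has modes $\pm1$ by \eqref{eq:eta}.
Conjugation by $a$ multiplies the component in $\g_j$ by $\omega^j$. So the
$\g_j$-components of $A_{-1}$, $\Phi$ and $A_1$ move to the modes $j-1$, $j$ and $j+1$. As
$A_1$ is the conjugate of $A_{-1}$, the result is a pair exactly when
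$A_{-1}\in\g_0\oplus\g_1\oplus\g_2$ and $\Phi$ is as in \eqref{eq:back}. Finally
$\db_A\xi=[A_{-1},\xi]$. The last assertion holds because $a$ intertwines the two
transport equations.
\end{proof}

We call $a\cdot\A$ the {\it B\"acklund transform} of $\A$ by $\xi$. The inverse operation
is the B\"acklund transformation by $-a\xi a^{-1}$. The proof shows that if $\Phi=0$, then
the new Higgs field lies in $\g_1\oplus\g_{-1}$. Three kinds of transformation will be
enough.

\medskip
\noindent{\bf Constant type.} The pair is trivial and $\xi$ is constant. The transform
$-X(\theta)\xi$ is the connection induced from the Levi-Civita connection by a homomorphism
$S^1\to G$.

\medskip
\noindent{\bf Projection type.} Here $G=U(n)$, and $\xi$ is $i\pi_L$ or $i(\pi_L-\Id)$,
where $\pi_L$ is the orthogonal projection onto a subbundle $L$ of any rank. Condition
\eqref{eq:back} says only that $L$ is $\db_A$-holomorphic.

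\medskip
\noindent{\bf Root type.} A {\it long root vector} is a $\GC$-conjugate of a highest root
vector of a simple ideal of $\g_\C$. We recall some standard facts. The long root vectors
of a simple ideal span it. Together with $0$ they form a closed algebraic cone, and $G$
acts transitively on the lines in this cone. For such a {\it long root line} $\ell$, the
space $\mathfrak s_\ell=\ell\oplus[\ell,\bar\ell]\oplus\bar\ell$ is the complexified Lie
algebra of the image $S_\ell$ of a homomorphism $SU(2)\to G$. The coroot
$\kappa_\ell(\omega)=e^{\theta\xi_\ell}$ is the image of
$\mathrm{diag}(\omega,\omega^{-1})$. For $\xi=\xi_\ell$ one has
\[\g_j=0\ \ (|j|>2),\qquad\g_2=\ell,\qquad\g_{-2}=\bar\ell,\qquad
[\g_\C,\ell]=\C\xi\oplus\g_1\oplus\g_2 .\]
The normaliser of $\ell$ is the parabolic subgroup with Lie algebra
$\g_0\oplus\g_1\oplus\g_2$. Consequently, for a bundle $\ell\subset\ad P\otimes\C$ of long
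root lines, $\xi_\ell$ satisfies \eqref{eq:back} if and only if {\it $\ell$ is
$\db_A$-holomorphic and orthogonal to $\Phi$}. Since $-\xi_\ell=\xi_{\bar\ell}$, the
inverse is again of root type. For $G=SU(2)$ and $\Phi=0$ these are the transformations of
\cite{P2}.

\section{Lowering degree using B\"acklund transformations}

For the unitary group, Theorem \ref{thm:finite} lets us run Uhlenbeck's argument on any two
pairs.

\begin{Theorem}\label{thm:wilson}
Two unitary pairs on an oriented Anosov surface have holonomies with equal traces along all
primitive closed geodesics if and only if, up to isomorphism, they are related by finitely
many B\"acklund transformations of projection type.
\end{Theorem}

\begin{proof}
One direction is contained in Theorem \ref{thm:back}. For the other, let $E'$ and $E$ be
the two bundles. Theorem \ref{thm:livsic} gives a unitary map $u:\pi^*E'\to\pi^*E$ with
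$X(u)+\A u-u\A'=0$. By Theorem \ref{thm:finite}, applied to $\mathrm{Hom}(E',E)$, we have
$u=u_p+\dots+u_{p+N}$. The lowest mode of the equation says that $u_p$ is holomorphic. So
its image agrees, off a finite set, with a holomorphic subbundle $L\subset E$.

If $N\geq1$, then $u^*u=\Id$ gives $u_{p+N}^*u_p=0$, and hence $\pi_Lu_{p+N}=0$. The
transformation by $i\pi_L$ replaces $u$ with $(\omega\pi_L+\Id-\pi_L)u$, whose modes lie
between $p+1$ and $p+N$. After at most $N$ steps $u$ has a single mode. The transformations
by $\pm i\,\Id$ move it to mode zero, and then $u$ is an isomorphism of pairs over $M$.
\end{proof}

For general $G$ we use two transformations of root type at a time, and we replace the
degree by the size of the type in (C). Put
$|\nu|^2=\sum_\beta\langle\beta,\nu\rangle^2$, the sum being over all roots. This is a
non-negative integer. We write $t=\omega^2$ and $\cG=\GC(\C[[t]])$, and we take types with
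respect to the variable $t$. If $h$ has type $\nu$, then $\Ad h$ has a pole of order
$\max_\beta\langle\beta,\nu\rangle$.

\begin{Lemma}\label{lem:lower}
Let $h\in\GC(\C((t)))$ have type $\nu$, and let $y$ be a long root vector. Suppose that
$\Ad h$ and $w=\Ad(h)y$ both have a pole of order $N\geq2$ in $t$. Then:
\begin{enumerate}
\item the leading coefficient of $w$ spans a long root line $\ell$;
\item the series $\Ad(\kappa_\ell(\omega))w$ begins with the power $\omega^{2-2N}$, and its
leading coefficient spans a long root line $\ell'\subset\mathfrak s_\ell$;
\item $\kappa_{\ell'}(\omega)\kappa_\ell(\omega)$ is a function of $t$ and, as such, a
null-homotopic loop;
\item the type $\nu'$ of $\kappa_{\ell'}(\omega)\kappa_\ell(\omega)h$ satisfies
$|\nu'|^2<|\nu|^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The series $t^Nw$ satisfies the homogeneous equations of the cone containing $y$. So does
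its constant term, which proves (1). Write $\kappa=\kappa_\ell$ and $\xi=\xi_\ell$, and let
$\g_j$ be the associated grading.

In $h=b\,\nu(t)^{-1}c$ we may arrange that $b(0)=\Id$ by conjugating $\nu$. Then $\ell$
lies in the space of weight $N$ for $\nu$, so $\nu$ takes values in the normaliser of
$\ell$. The centraliser of $\kappa$ is a Levi factor of this parabolic subgroup. After a
further conjugation of $\nu$ by an element of the unipotent radical, we may thus assume
that $\nu$ commutes with $\kappa$ and that $b(0)=p\in\exp(\g_1\oplus\g_2)$. Now $\nu$ has
weights $N$, $0$ and $-N$ on $\ell$, $\xi$ and $\bar\ell$.

We can write $b=\exp(te)b_1$ with $e\in\bar\ell$ and $b_1=\exp(Y)p$, where
$Y\in t\g_\C[[t]]$ and the coefficient of $t$ in $Y$ has no component in $\g_{-2}$. Since
$\Ad\kappa(s)$ multiplies $\g_j$ by $s^j$,
\[b_2:=\kappa(\omega)b_1\kappa(\omega)^{-1}=\Id+O(\omega),\qquad
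b_3:=\kappa(t)b_1\kappa(t)^{-1}\in\cG,\]
and
\begin{equation}\label{eq:half}
\kappa(\omega)h=\exp(e)\,b_2\,\kappa(\omega)\,\nu(t)^{-1}c .
\end{equation}

Expand $\Ad(\nu(t)^{-1}c)y=t^{-N}(E_0+tE_1+t^2E_2+\cdots)$. Then $E_0$ spans $\ell$, and
$E_k$ involves only $\nu$-weights $\geq N-k$. The vector $E_1$ is tangent to the cone at
$E_0$, so it lies in $\C\xi\oplus\g_1\oplus\g_2$. As $N\geq2$, the bound on the weights
shows that $E_1$ has no component along $\xi$ and that $E_2$ has none in $\g_{-2}$.
Therefore
\[\Ad\kappa(\omega)(E_0+tE_1+t^2E_2+\cdots)=\omega^2E_0+O(\omega^3).\]
Together with \eqref{eq:half} this proves (2), with $\ell'=\Ad(\exp e)\ell$.

By the Iwasawa decomposition of $SL(2,\C)$, we have $\exp e=kp'$ with $k\in S_\ell$ and
$p'\in\exp(\C\xi)\exp(\ell)$. Thus $\ell'=\Ad(k)\ell$ and $\kappa_{\ell'}=k\kappa k^{-1}$.
So $\kappa_{\ell'}(\omega)\kappa(\omega)$ is the image of an $SU(2)$-valued function which
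is even in $\omega$. This proves (3). By \eqref{eq:half},
\[\kappa_{\ell'}(\omega)\kappa(\omega)h
=k\,\bigl(\kappa(\omega)p'\kappa(\omega)^{-1}\bigr)\,b_3\;\kappa(t)\nu(t)^{-1}\,c .\]
The first three factors lie in $\cG$, so $\nu'=\nu-\kappa$ in additive notation. Since
$\kappa$ is the coroot of a root taking the value $N$ on $\nu$, we get
$|\nu'|^2=|\nu|^2-(N-1)|\kappa|^2$.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{thm:main}
Let $(M,g)$ be a closed connected Anosov manifold and let $G$ be a compact connected Lie
group.
\begin{enumerate}
\item If $\dim M\geq3$, every transparent pair on a principal $G$-bundle is trivial.
\item If $M$ is an orientable surface, a connection on a principal $G$-bundle is
transparent if and only if, up to isomorphism, it is obtained from the trivial connection
by finitely many B\"acklund transformations. One transformation of constant type followed
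by an even number of root type is enough, and the Higgs field then vanishes after every
second transformation of root type.
\end{enumerate}
\end{Theorem}

\begin{proof}
Part (1) follows from Lemma \ref{lem:framing} and Theorem \ref{thm:high}. In part (2),
Theorem \ref{thm:back} gives one implication. For the other, let $A$ be a transparent
connection with framing $u$, so that $\sigma u=uq$ and $q^2=\Id$.

\smallskip
\noindent{\it Normalisation.} As $q$ lies in a maximal torus $T$, there is a cocharacter
$\gamma$ of $T$ with $\gamma(-1)=q$. On each fibre $u\gamma(\omega)$ is a function of $t$,
and its homotopy class does not depend on the fibre. Since $\pi_1(T)\to\pi_1(G)$ is onto,
we can add twice a cocharacter to $\gamma$ so that
\begin{equation}\label{eq:null}
u\gamma(\omega)\ \text{ is a null-homotopic loop in $t$ on each fibre.}
\end{equation}
Choose a non-zero holomorphic $1$-form $\tau_1\in\Omega_1$, with zero set $\Sigma_0$.
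Solving $\eta_-\tau_{k+2}=-\eta_+\tau_k$ successively gives an odd series
$\tau=\tau_1+\tau_3+\cdots\in\cR(M)$. Off $\Sigma_0$ put
\[h=u\gamma(\tau)=u\gamma(\omega)\,\gamma(\tau/\omega).\]
At $x\notin\Sigma_0$ the last factor lies in $\cG$. So $h(x)\in\GC(\C((t)))$, and by
\eqref{eq:null} its type $\nu_x$ lies in the coroot lattice. Since $u$ has finite degree,
the pole orders of $\Ad h(x)$ are bounded. Let $N$ be their maximum.

\smallskip
\noindent{\it The case $N\leq1$.} A non-zero element of the coroot lattice pairs to at
least $2$ with some root. Indeed, in a shortest expression of it as a sum of coroots, any
two summands have non-negative inner product. Hence $\nu_x=0$ for all $x\notin\Sigma_0$.
Then $u\gamma(\omega)$ lies in $\cG$, so by (I) it is constant on these fibres, and by
continuity on all fibres. Thus $u=k(x)\gamma(\omega)^{-1}$ locally. This says that $A$ is
isomorphic to a transform of constant type.

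\smallskip
\noindent{\it The case $N\geq2$.} The long root vectors span $[\g_\C,\g_\C]$, so for one of
them, $y$, the series $w=\Ad(h)y$ has a pole of order $N$ at some point. Let $y=\sum y_j$
be its decomposition into weight vectors for $\gamma$. For large $p$,
\[\hat w=\tau^pw=\Ad(u)\sum_j\tau^{p+j}y_j\]
is a formal series with smooth coefficients on all of $M$, and $X\hat w+[A,\hat w]=0$. Its
lowest mode, $p-2N$, is therefore a non-zero holomorphic section of
$\ad P\otimes K_M^{p-2N}$. Let $\Sigma$ be the union of its finitely many zeros with
$\Sigma_0$. The section spans a holomorphic line bundle $\ell$, which extends across
$\Sigma$. By Lemma \ref{lem:lower}(1) and continuity, $\ell$ consists of long root lines.
So we can apply the B\"acklund transformation $a=\kappa_\ell(\omega)$. It gives a pair
$(A',\Phi')$ with $\Phi'\in\g_1\oplus\g_{-1}$.

The series $\Ad(a)\hat w$ solves the adjoint transport equation of the new pair. By Lemma
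\ref{lem:lower}(2), applied at the points outside $\Sigma$, its lowest mode is $p+2-2N$.
This mode is again holomorphic, and it spans a $\db_{A'}$-holomorphic bundle $\ell'$ of
long root lines. As $\ell'\subset\mathfrak s_\ell\subset\g_{-2}\oplus\g_0\oplus\g_2$, it is
orthogonal to $\Phi'$. So we can apply a second transformation
$a'=\kappa_{\ell'}(\omega)$.

By Lemma \ref{lem:lower}(3) and continuity, the framing $u''=a'au$ satisfies
$\sigma u''=u''q$ and \eqref{eq:null}. By Lemma \ref{lem:framing} its pair has no Higgs
field. We are back in the initial situation, with the same $\gamma$ and $\tau$. By Lemma
\ref{lem:lower}(4), $|\nu_x|^2$ has decreased at every $x\notin\Sigma$.

\smallskip
\noindent{\it Termination.} Suppose that the case $N\leq1$ were never reached. Pick $x$
outside the countable union of the finite sets $\Sigma$ that occur. The values $|\nu_x|^2$
would form an infinite strictly decreasing sequence of non-negative integers. So the
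process stops, and inverting its steps proves (2).
\end{proof}

\begin{Remark}
If $G$ is simply connected, $\gamma$ is a sum of coroots of long roots, so the first
transformation is itself a composite of transformations of root type. For $G=SU(2)$ we have
$\g_{\pm1}=0$ and no Higgs field appears. In negative curvature this case is the main
theorem of \cite{P2}.
\end{Remark}

\begin{Remark}
Two related problems are not settled here. The first is that of non-compact structure
groups. Theorem \ref{thm:finite} applies to them, but the proof of Theorem \ref{thm:high}
needs a definite invariant form on $\g$. The second is the comparison of two arbitrary
unitary connections in dimension at least three. There the holonomy traces are conjectured
to determine the connection in odd dimensions \cite{CL1}, and there are counterexamples in
even dimensions \cite{CL2}.
\end{Remark}

\end{document}
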